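\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}\newcommand{\TT}{\mathbb T}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}
\newcommand{\one}{\mathbf 1}\newcommand{\ft}{\widehat}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Proof}{\noindent{\bf Proof.} }
\newcommand{\Qed}{\hfill$\blacksquare$\medskip}
\newcommand{\step}[1]{\smallskip\noindent{\em #1}\ }
\renewcommand{\thesection}{\S\arabic{section}.}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{dfn}{Definition}
\begin{document}

\begin{center}{\Large\bf Spectra, tilings, levels and periods}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Kolountzakis proved that if $(\Omega,D)$ is a tight spectral pair, then the spectra of $\Omega$ are the tiling sets of $D$. For subsets of a lattice we obtain such a correspondence with no tightness hypothesis, in both directions. For every measurable $\Omega\subset\RR^d$, $d\ge2$, of finite positive measure there are a bounded open set $D$ and an integer $\ell$ such that $\Lambda\subset\ZZ^d$ is a spectrum of $\Omega$ if and only if $D+\Lambda$ is a tiling at level $\ell$. Conversely, for every bounded measurable $D$ and every $\ell$, the level $\ell$ tiling sets of $D$ in $\ZZ^d$ are the images, under a local rule, of the spectra of a polyhedral set in $\RR^{d+1}$. It follows that a planar set with a spectrum inside a lattice has a periodic spectrum, that in every dimension $d\ge3$ some polyhedral spectral set has no periodic spectrum, and that spectrality of polyhedral sets in $\RR^3$ is undecidable.
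\end{abstract}

\section{Introduction}

\noindent{\bf Notation.}\\
Throughout $d\ge2$. We write $e(t)=e^{2\pi it}$, $\ZZ_n=\ZZ/n\ZZ$, and $\epsilon_1,\dots,\epsilon_d$ for the unit vectors. Lebesgue measure is $|\cdot|$ and cardinality is $\#$. We put $\widetilde g(x)=\overline{g(-x)}$ and say that $g$ {\em annihilates} $b$ if $g*b=0$. {\em Periodic} means invariant under a lattice of full rank. A {\em polyhedral set} is the interior of a finite union of polytopes with rational vertices.

\begin{dfn}[Spectra and tilings]
A set $\Lambda\subset\RR^d$ is a {\em spectrum} of $\Omega$ if the functions $e(\ip\lambda x)$, $\lambda\in\Lambda$, form an orthogonal basis of $L^2(\Omega)$. We call $D+\Lambda$ a {\em tiling at level $\ell$} if $\sum_\lambda\one_D(x-\lambda)=\ell$ a.e., and a {\em packing} if this sum is at most $1$ a.e. The level is $1$ unless stated otherwise.
\end{dfn}

\begin{dfn}[Tight spectral pairs]
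Bounded open sets $\Omega,D$ with $|\Omega||D|=1$ form a {\em tight spectral pair} if $\ft{\one_\Omega}$ has no zero in $D-D$ and $\ft{\one_D}$ has no zero in $\Omega-\Omega$.
\end{dfn}

Fuglede \cite{F} conjectured that a set has a spectrum exactly when it tiles. This is true for convex bodies \cite{LM}, but both implications fail in general (see \cite{T,KM}), even in the plane \cite{Z}. A more precise question is whether the {\em family} of spectra of one set is the family of tiling sets of another. Lagarias, Reeds and Wang \cite{LRW} and Iosevich and Pedersen \cite{IP} showed that for the cube the two families agree. Kolountzakis \cite[Theorem 9]{K} proved that, for every tight spectral pair, $\Lambda$ is a spectrum of $\Omega$ if and only if $D+\Lambda$ is a tiling.

Our purpose is to dispense with the tight pair. We prove the following.

\begin{itemize}
\item {\em Spectra are tilings} (Theorem \ref{th:A}). For every $\Omega$ of finite positive measure there are $D$ and $\ell$ such that every level $\ell$ tiling set of $D$ in $\RR^d$ is a spectrum of $\Omega$, and every spectrum contained in $\ZZ^d$ is such a tiling set.
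\item {\em Tilings are spectra} (Theorem \ref{th:B}). For every bounded $D$ and every $\ell$ there is a polyhedral $\Omega\subset\RR^{d+1}$ whose spectra are mapped by a local rule onto the level $\ell$ tiling sets of $D$ in $\ZZ^d$. The same holds for tiles in $\ZZ^d\times G_0$, with $G_0$ any finite abelian group.
\end{itemize}
One cannot demand $\ell=1$ in the first statement, or equality of the two families in the second; see the Remark after Theorem \ref{th:A}.

On the line every spectrum of a bounded set is periodic \cite{IK}. Tiles with no periodic tiling were found by Greenfeld and Tao \cite{GT2} in high dimension, and by OpenAI \cite{O} in dimension $3$. Tiling is undecidable \cite{GT3}, already in dimension $3$ \cite{DL}. We know of no earlier spectral set without a periodic spectrum, in any dimension. We obtain one in $\RR^3$, and show that $3$ is the least such dimension among sets having a spectrum inside a lattice (Corollary \ref{cor:per}). We also show that spectrality is undecidable in $\RR^3$ (Corollary \ref{cor:und}).

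Two questions remain open. The theorem of \cite{K} covers all real spectra of a tight pair, whereas we do not know whether one set $D$ can also account for the non-lattice spectra of a general $\Omega$. Nor do we know whether every bounded planar spectral set has a periodic spectrum.

We shall use two results of \cite{K}, stated here after a dilation.
\begin{itemize}
\item[(K1)] \cite[Theorem 1]{K} $\Lambda$ is a spectrum of $\Omega$ if and only if $\sum_\lambda|\ft{\one_\Omega}(x-\lambda)|^2=|\Omega|^2$ for all $x$.
\item[(K2)] \cite[Theorem 8]{K} Let $\Omega,D$ be bounded open sets with $|\Omega||D|=1$. Suppose that the exponentials of $\Lambda$ are orthogonal on $\Omega$ and that $D+\Lambda$ is a packing. Then $\Lambda$ is a spectrum if and only if $D+\Lambda$ is a tiling.
\end{itemize}

The architecture of \S5 is that of \cite{O}, which builds on \cite{GT2,GT3}. From it we take the cyclic group with coprime factors, the storage of a letter as the dependence of an output on a digit, the scheme of invariance, cyclic exclusion and activation tests, the sheared high digit, and the two seeds sharing an auxiliary coordinate. In \cite{O} the tests are tiling equations. What is new here is that they are enforced by orthogonality, which needs different tests, and that they encode an arbitrary tiling problem.

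\section{Two results about integer-valued functions}

Let $\Gamma=\ZZ^d\times G_0$ with $G_0$ finite abelian, and let $\bar w$ be the $\ZZ^d$-component of $w\in\Gamma$. A subgroup $L\subset\ZZ^d$ is {\em primitive} if $\ZZ^d/L$ is torsion-free. The {\em $L$-slices} of a function on $\Gamma$ are its restrictions to the cosets of $L\times G_0$.

Part (i) below is the known dilation lemma \cite{KS,B,GT1}. Part (ii) is an iterated form of the structure and slicing results of \cite{GT1,GT4}; compare \cite{HK}.

\begin{theorem}\label{th:dec}
Let $f:\Gamma\to\ZZ$ be finitely supported and let $C\ge1$ be an integer. There are multiples $q,m\ge2$ of $\#G_0$, a constant $C'$ and a finite family $\mathcal L\ni\{0\}$ of primitive subgroups such that every $b:\Gamma\to\ZZ$ with $|b|\le C$ and $f*b=0$ has the following properties.

(i) $f_r*b=0$ for all positive $r\equiv1\pmod q$, where $f_r=\sum_wf(w)\delta_{rw}$.

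(ii) $b=\sum_{L\in\mathcal L}\psi_L$, where $\psi_L$ is real, bounded by $C'$, invariant under $mL$ and under every period of $b$, and annihilated by every $L$-slice of $f$.
\end{theorem}

\Proof (i) Let $p>C\|f\|_1$ be prime. Then $f_p*b\equiv f^{*p}*b=0\pmod p$ and $|f_p*b|<p$, so $f_p*b=0$. Iterate, and take $q=2\,\#G_0\,(C\|f\|_1)!$.

(ii) Let $\mathcal V$ be the space of bounded real functions annihilated by all the $f_r$ in (i). Call $\bar w-\bar u$ a {\em difference} if $u,w\in\operatorname{supp}f$. Let $\mathcal L$ consist of the intersections of $\ZZ^d$ with the subspaces spanned by sets of differences. Choose $q=q_0\mid q_1\mid\dots\mid q_d=m$ so that, if $L\in\mathcal L$ has rank $j$ and $v\notin L$ is a difference, then $q_j(L+\ZZ v)\supset q_{j+1}L'$ for some $L'\in\mathcal L$ of rank $j+1$.

We show, by downward induction on the rank $j$ of $L$, that every $\varphi\in\mathcal V$ invariant under $q_jL$ has a decomposition as in (ii), with terms $O(\|\varphi\|_\infty)$. The case $L=\{0\}$ is the theorem.

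Let $v_1,\dots,v_s$ be the differences outside $L$. Using a Banach limit, put
$$P_i\varphi(x)=\operatorname{LIM}_n\varphi(x-nq_jv_i).$$
The contraction $P_i$ commutes with translations, so it preserves $\mathcal V$ and all periods. It projects onto the functions with period $q_jv_i$. Put $\psi=(1-P_s)\cdots(1-P_1)\varphi$. Then
$$\varphi-\psi=\sum_iP_i(1-P_{i-1})\cdots(1-P_1)\varphi,$$
and the induction hypothesis applies to each term.

It remains to see that the $L$-slice $f'$ through $u\in\operatorname{supp}f$ annihilates $\psi$. Evaluating $f_{1+nq_j}*\varphi=0$ at $x+nq_j\bar u$ gives
$$f'*\varphi(x)=-\sum_{\bar w-\bar u\notin L}f(w)\,\varphi\big(x-w-nq_j(\bar w-\bar u)\big).$$
Taking the limit in $n$ writes $f'*\varphi$ as a sum of functions, each having one of the periods $q_jv_i$. The operator $(1-P_s)\cdots(1-P_1)$ kills all of them, so $f'*\psi=0$. \Qed

In one variable the next result is a form of the Szeg\H o--Helson theorem, which was applied to tilings in \cite{KL}.

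\begin{theorem}\label{th:gap}
Let $0\ne\varphi\in\ell^1(\ZZ^k)$ and let $\Sigma$ be a finite set of algebraic integers. Some finitely supported $P\neq0$ annihilates every $b:\ZZ^k\to\Sigma$ with $\varphi*b=0$.
\end{theorem}

\Proof The case $k=0$ is trivial. Let $R_n=[-2n,2n]^k\cap\ZZ^k$ and $N=\#R_n$. The family of functions $b$ is translation invariant. So if there is no $P$, then for every $n$ the vectors $(b(-x))_{x\in R_n}$ span $\CC^{R_n}$, and $N$ of them are the rows of a nonsingular matrix $T$. The norm of $\det T$ is a nonzero integer, and its conjugates are at most $(CN)^N$. Hence
\begin{equation}\label{eq:det}
|\det T|\ge N^{-cN},
\end{equation}
where $C$ and $c$ depend only on $\Sigma$.

Choose open cubes $U',U\subset\TT^k$ with $\overline{U'}\subset U$ and $\ft\varphi\neq0$ on $\overline U$. Let $\kappa\in C_c^\infty(U)$ equal $1$ near $\overline{U'}$, and let $\eta\in C_c^\infty((-2,2)^k)$ equal $1$ on $[0,1]^k$. For $\theta\in U'\cap\frac1n\ZZ^k$ put $v_\theta(x)=\eta(x/n)e(\ip\theta x)$. There are at least $\gamma N$ such $\theta$ for large $n$, with $\gamma>0$ fixed.

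Write $v_\theta=v'+v''$ with $\ft{v'}=\kappa\ft{v_\theta}$. By Wiener's lemma $v'\in\varphi*\ell^1$, so $v'*b=0$. By Poisson summation, $(1-\kappa)\ft{v_\theta}$ and each of its derivatives are $O(n^{-A})$ for every $A$, uniformly in $\theta$. So $\|v''\|_1=O(n^{-A})$, and the entries of $Tv_\theta$ are $O(n^{-A})$.

The $v_\theta$ are orthogonal on $[0,n)^k$, so $\|\sum c_\theta v_\theta\|_2\ge\|(c_\theta)\|_2$. Therefore at least $\gamma N$ singular values of $T$ are $O(Nn^{-A})$. The others are at most $CN$. For large $A$ and $n\to\infty$ this contradicts \eqref{eq:det}. \Qed

\section{Spectra are tilings}

\begin{theorem}\label{th:A}
Let $\Omega\subset\RR^d$ be measurable, $0<|\Omega|<\infty$. There are a bounded open set $D$ and an integer $\ell\ge1$ such that:

(i) if $\Lambda\subset\ZZ^d$ is a spectrum of $\Omega$, then $D+\Lambda$ is a tiling at level $\ell$;

(ii) if $\Lambda\subset\RR^d$ and $D+\Lambda$ is a tiling at level $\ell$, then $\Lambda$ is a spectrum of $\Omega$.
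\end{theorem}

\Proof If $\Omega$ has no spectrum in $\ZZ^d$, let $D$ be a ball and $\ell=1$. Otherwise fix a spectrum $\Lambda_0\subset\ZZ^d$. By completeness $\Omega$ projects injectively to $\TT^d$, up to a null set.

For $y\in\RR^d$ and $n\in\ZZ^d$ put $\varphi_y(n)=|\ft{\one_\Omega}(y+n)|^2$, and let $\varphi=\varphi_0$. The numbers $\ft{\one_\Omega}(y+n)$ are the Fourier coefficients of a function on $\TT^d$ whose modulus is the indicator of the projection of $\Omega$. Hence
\begin{equation}\label{eq:phi}
\sum_n\varphi_y(n)=|\Omega|,\qquad|\ft{\varphi_y}|\le\ft\varphi .
\end{equation}

Let $\mathcal B$ be the set of $b:\ZZ^d\to\{-1,0,1\}$ with $\varphi*b=0$. Let $I$ be the ideal of finitely supported functions annihilating all of $\mathcal B$. It is defined by linear equations with integer coefficients, so by Hilbert's basis theorem it has finitely many integer-valued generators $P_j$. Put $f=\sum P_j*\widetilde{P_j}\in I$. For every $P\in I$, the function $\ft P$ vanishes wherever $\ft f$ does.

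\step{Step 1: eigenfunctions.} Apply Theorem \ref{th:dec} to $f$, with $C=1$ and $G_0$ trivial. For $L\in\mathcal L$ and a character $\chi$ of $L/mL$ let
$$\Xi=\{\xi\in\TT^d:\ e(\ip\xi l)=\chi(l)\text{ for all }l\in L\}.$$
This is a coset of a connected subtorus. A {\em $\Xi$-function} is a bounded $\psi$ with $\psi(x+l)=\chi(l)\psi(x)$ for $l\in L$.

Write $\ZZ^d=L\oplus M$. For $g\in\ell^1$ and $u\in M$ put $g_\Xi(u)=\sum_{l\in L}g(u+l)\overline{\chi(l)}$. For $\xi\in\Xi$ and a $\Xi$-function $\psi$,
\begin{equation}\label{eq:xi}
\ft g(\xi)=\sum_{u\in M}g_\Xi(u)e(-\ip\xi u),\qquad g*\psi(x)=\sum_{u\in M}g_\Xi(u)\psi(x-u).
\end{equation}
So $\ft g\equiv0$ on $\Xi$ exactly when $g_\Xi=0$, and then $g$ annihilates all $\Xi$-functions. Conversely, if every $L$-slice of $f$ annihilates a nonzero $\Xi$-function, then $f_\Xi=0$.

Let $\mathcal Z$ be the finite family of those $\Xi$ on which $\ft f\equiv0$. Split each $\psi_L$ according to the characters of $L/mL$. We find that every $b:\ZZ^d\to\{-1,0,1\}$ with $f*b=0$ is a sum
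\begin{equation}\label{eq:sum}
b=\sum_{\Xi\in\mathcal Z}b_\Xi,\qquad b_\Xi\text{ a $\Xi$-function}.
\end{equation}

\step{Step 2: $\ft\varphi$ vanishes on every $\Xi\in\mathcal Z$.} Suppose that this fails for some $\Xi$, which we may take to be maximal under inclusion. For every other $\Xi'\in\mathcal Z$, with data $L',\chi'$, there is $l'\in L'$ such that $e(\ip\xi{l'})-\chi'(l')$ does not vanish identically on $\Xi$. Let $P$ be the convolution of the functions $\delta_{-l'}-\chi'(l')\delta_0$.

For $b\in\mathcal B$, \eqref{eq:sum} shows that $P*b=P*b_\Xi$ is a $\Xi$-function. Its values lie in a fixed finite subset of $\ZZ[e(1/m)]$. By \eqref{eq:xi}, its restriction to $M$ is annihilated by $\varphi_\Xi\neq0$. Theorem \ref{th:gap} gives $P'\ne0$, finitely supported in $M$, which annihilates all these restrictions, and hence all the $P*b$. Thus $P'*P\in I$, so its Fourier transform vanishes on $\Xi$. But this transform is a product of real-analytic functions, none identically zero on the connected manifold $\Xi$. This is a contradiction.

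By \eqref{eq:phi} and \eqref{eq:sum} we conclude that a function $b:\ZZ^d\to\{-1,0,1\}$ lies in $\mathcal B$ if and only if $f*b=0$, and that then $\varphi_y*b=0$ for every $y$.

\step{Step 3: from $f$ to sets.} Let $\mathcal Z=\{\Xi_1,\dots,\Xi_s\}$, with data $L_i,\chi_i$. Since $\ft\varphi(0)\ne0$, there is $l_i\in L_i$ with $\chi_i(l_i)\ne1$. Let $l_0=\epsilon_1$. After multiplying the $l_i$ by rapidly increasing integers $\equiv1\pmod m$, the sums $\sum_{i=0}^st_il_i$, $0\le t_i<m$, are distinct. They form a set $F_0\ni0$, and $\one_{F_0}\in I$ by \eqref{eq:sum}.

Let $b:\ZZ^d\to\{-1,0,1\}$ be annihilated by $\one_{F_0}$. By Theorem \ref{th:dec}(i),
$$\delta_n*b=-\sum_{w\in F_0\setminus\{0\}}\delta_{n+rw}*b$$
for all $r$ in an infinite progression which contains $1$ and does not depend on $b$. Write $f$ as a sum of terms $\pm\delta_n$. Apply the identity with $r=1$ to the positive terms, so that all terms become negative. Then apply it to each term with its own $r$, these $r$ increasing so fast that all the resulting points are distinct. We obtain a finite set $F$ with $\one_F*b=f*b$ for all such $b$. Therefore, for $b:\ZZ^d\to\{-1,0,1\}$,
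\begin{equation}\label{eq:two}
b\in\mathcal B\iff\one_F*b=\one_{F_0}*b=0 .
\end{equation}

\step{Step 4: the set $D$.} Take $t\in\ZZ^d$ so large that the following unions are disjoint:
$$F_*=F\cup(F_0+t),\quad F_j=F\cup(F_0+t+\epsilon_j),\quad F_{d+j}=(F+\epsilon_j)\cup(F_0+t),$$
where $1\le j\le d$. Let $C_1,\dots,C_{2d}$ be open balls of distinct radii whose closures are disjoint and lie in $(0,1)^d$. Let $C_*$ be the complement of these closures in $(0,1)^d$, and put
$$D=(F_*+C_*)\cup\bigcup_{j=1}^{2d}(F_j+C_j).$$

If $\Lambda\subset\ZZ^d$ is a spectrum, then $\one_\Lambda-\one_{\Lambda_0+v}\in\mathcal B$ for all $v\in\ZZ^d$, by (K1). So $\one_F*\one_\Lambda$ and $\one_{F_0}*\one_\Lambda$ are constants independent of $\Lambda$. Taking $\ell$ to be their sum proves (i).

Now let $\Lambda\subset\RR^d$ and let $D+\Lambda$ tile at level $\ell$. Then $\Lambda$ has density $\ell/|D|$, as does $\Lambda_0$. Fix $x\in\RR^d$. Almost every point of the sphere $x+\partial C_j$ lies on no other sphere or hyperplane bounding the sets $D+\lambda$. At such a point the jump of $\sum_\lambda\one_D(\cdot-\lambda)$ across the sphere is
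$$\sum_n(\one_{F_j}-\one_{F_*})(n)\,\one_\Lambda(x-n),$$
and this must vanish.

Put $\Lambda_x=(\Lambda-x)\cap\ZZ^d$. We have shown that $\one_F*\one_{\Lambda_x}$ and $\one_{F_0}*\one_{\Lambda_x}$ are constant. So $\Lambda_x$ has a density $\rho_x$, which is at least $1/\#F_0$ unless $\Lambda_x$ is empty. In particular $\Lambda$ meets only finitely many cosets of $\ZZ^d$. By \eqref{eq:two}, $\one_{\Lambda_x}-\one_{\Lambda_x+v}\in\mathcal B$ for all $v\in\ZZ^d$. Hence $\varphi_y*\one_{\Lambda_x}$ is constant, and by \eqref{eq:phi} it equals $\rho_x|\Omega|$. Summing over the cosets,
$$\sum_{\lambda\in\Lambda}|\ft{\one_\Omega}(y-\lambda)|^2=|\Omega|\,\ell/|D|\qquad(y\in\RR^d).$$
The case $\Lambda=\Lambda_0$ shows that the right side is $|\Omega|^2$, and (K1) gives (ii). \Qed

\noindent{\bf Remark.} Zhang \cite{Z} found a spectral non-tile $A_+$ and a non-spectral tile $A_-$ in $\ZZ_{60}\times\ZZ_{12}$. The preimage of $A_+$ in $\ZZ^2$ is a spectrum of a union of rectangles. It is not a level $1$ tiling set of any $D$, since almost every set $(D-y)\cap\ZZ^2$ would project to a tiling complement of $A_+$. Dually, the preimage of $A_-$ is a tiling set but not a spectrum of any planar $\Omega$. Indeed, almost every section of $\Omega$ by a coset of $\frac1{60}\ZZ\times\frac1{12}\ZZ$ would give a spectrum of $A_-$.

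\section{Tilings as systems of partly periodic functions}

\begin{dfn}[Line systems]
A {\em line system} on $\ZZ^d$ consists of an integer $m\ge2$, finitely many {\em channels} $(\Sigma_i,L_i)$, and a {\em rule} $\mathcal R\subset\ZZ_m^d\times\prod\Sigma_i$. Here $\Sigma_i$ is a finite nonempty alphabet and $L_i\neq\{0\}$ is a primitive subgroup. A {\em solution} $(\mu,u)$ consists of $L_i$-invariant functions $u_i:\ZZ^d\to\Sigma_i$ and a {\em marker} $\mu(x)=\alpha x+c\in\ZZ_m^d$, with $\alpha$ a unit of $\ZZ_m$, such that $(\mu(x),u(x))\in\mathcal R$ for all $x$. It is {\em normalized} if $\mu(x)=x\bmod m$.
\end{dfn}

\begin{theorem}\label{th:line}
Let $0\neq f:\Gamma\to\ZZ_{\ge0}$ be finitely supported and let $\ell\ge1$ be an integer. There are a line system, with $\#G_0\mid m$, and nonempty families $\mathcal A(\rho)$, $\rho\in\mathcal R$, of subsets of $G_0$, with the following properties.

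(i) If $(\mu,u)$ is a solution and $S_x\in\mathcal A(\mu(x),u(x))$ for all $x$, then the set $A=\{(x,g):\alpha g\in S_x\}$ satisfies $f*\one_A=\ell$.

(ii) Every $A$ with $f*\one_A=\ell$ arises in this way from a normalized solution, which is periodic if $A$ is.
\end{theorem}

\Proof Let $s=\sum f$. The equation says that $f$ annihilates $s\one_A-\ell$. Apply Theorem \ref{th:dec} with $C=s+\ell$.

For $L\in\mathcal L$ let $\mathcal N_L$ be the space of real functions on $\ZZ_m^d\times G_0$ whose lifts to $\Gamma$ are annihilated by every $L$-slice of $f$. Its complexification is spanned by characters. Since the slices are integer-valued, this set of characters is closed under Galois conjugation. Thus $\mathcal N_L$ is invariant under translations and under dilations by units of $\ZZ_m$.

There is one channel for each $L\neq\{0\}$. Its alphabet is a finite subset of $\mathcal N_L$ which comes uniformly within $1/(2\#\mathcal L)$ of every element of $\mathcal N_L$ bounded by $C'$. For $\rho=(y,(\Psi_L)_{L\neq0})$, let $\mathcal A(\rho)$ consist of the sets $S$ for which some $\Psi_0\in\mathcal N_{\{0\}}$ satisfies
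$$\Big|s\one_S(g)-\ell-\sum_{L\in\mathcal L}\Psi_L(y,g)\Big|\le\tfrac12\qquad(g\in G_0).$$
The rule is that $\mathcal A(\rho)$ be nonempty.

(i) Let $u_0(x)$ be a witness $\Psi_0$ for $S_x$, and put $\psi_L(x,g)=u_L(x)(\mu(x),\alpha g)$. On each coset of $L\times G_0$ this function agrees with a dilated translate of one element of $\mathcal N_L$. So the $L$-slices annihilate it, and $f*\psi_L=0$. Since $|s\one_A-\ell-\sum\psi_L|\le\frac12$, we get $|s(f*\one_A-\ell)|\le s/2$. The integer $f*\one_A-\ell$ is therefore $0$.

(ii) Write $s\one_A-\ell=\sum\psi_L$ as in Theorem \ref{th:dec}. As $L\cap m\ZZ^d=mL$, the restriction of $\psi_L$ to $(x+L)\times G_0$ descends to the image of this coset in $\ZZ_m^d\times G_0$. Extended by zero, it is an element of $\mathcal N_L$ depending only on $x+L$. For $L\neq\{0\}$ round it to a letter $u_L(x)$ by a fixed procedure. For $L=\{0\}$ it serves as the witness. \Qed

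\section{Testing a line system by orthogonality}

Fix a line system and an integer $\kappa$.

\step{Channels.} Add $d+1$ channels with alphabet $\ZZ_m$, whose letters we call $\mu_0,\dots,\mu_d$. Their subgroups are $\{x_1+\dots+x_d=0\}$ for $\mu_0$ and $\{x_j=0\}$ for $\mu_j$. All the channels so far are called {\em ordinary}. Add also two {\em seed} channels, indexed by $s=0,1$, with one letter each. A {\em forbidden list} is one of the following:
\begin{itemize}
\item a letter from each ordinary channel, such that $\mu_0\ne\mu_1+\dots+\mu_d$ or $((\mu_1,\dots,\mu_d),u)\notin\mathcal R$;
\item the letter of seed $s$ together with a letter $\mu_1\neq s$.
\end{itemize}

\step{The group.} Choose distinct primes $a_0,a_1$ not dividing $m$. Choose a multiple $n\ge m(a_0+a_1)$ of $m$ with $n\equiv a_0+a_1\pmod{a_0a_1}$. Then choose primes $b_0,b_1>n$, primes $a_i,b_i$ for each ordinary channel, a prime $q_{i\sigma}>a_ib_i$ for each letter $\sigma$ of each channel $i$, and a prime $p\ge\kappa$. All these primes are to be distinct and prime to $n$. Put $q_i=\prod_\sigma q_{i\sigma}$, $H_i=\ZZ_{a_i}\times\ZZ_{b_i}$, and
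$$G=\ZZ^d\times V,\qquad V=\ZZ_p\times\ZZ_n\times\prod_i(H_i\times\ZZ_{q_i^2}).$$
The group $V$ is cyclic. Write the elements of $G$ as $(x,v,w,(y_i,z_i)_i)$, and let $k_i=z_i\bmod q_i$. Let $B$ be the kernel of the homomorphism
$$G\to X=\ZZ^d\times\prod_i\ZZ_{q_i},\qquad\gamma\mapsto\bar\gamma=(x,k).$$
Let $\chi_i$ be a faithful character of $H_i$, regarded as a character of $G$.

A {\em graph} is a subset of $G$ with exactly one point over each point of $X$. Its coordinates $v,w,y_i,z_i$ are then functions on $X$. A {\em test} is a set $T\subset\ft G$ of normalized Haar measure $1/\#B$. We put
$$\varphi_T(\gamma)=\#B\int_T\omega(\gamma)\,d\omega .$$
A graph {\em passes} $T$ if $\varphi_T$ vanishes at the differences of its distinct points. It passes {\em within range $M$} if this holds for the differences with $|x|\le M$.

\begin{theorem}\label{th:tests}
There are tests $T_0=B^\perp,T_1,\dots,T_r$, polyhedral up to null sets, and a number $M$ with the following properties.

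(i) A graph that passes all the tests within range $M$ determines a solution $(\mu,u)$ and a function $v:\ZZ^d\to\ZZ_p$. Their values at $x$ are read, by a fixed rule, from the points of the graph over $x$.

(ii) Every normalized solution, together with any function $v$, is determined by a graph that passes all the tests. This graph is periodic if $u$ and $v$ are.
\end{theorem}

\Proof We have $\varphi_{T_0}=\one_B$, so every graph passes $T_0$. Identify $B^\perp$ with $\ft X$.

\step{Invariance tests.} For a channel $i$ and $0\neq g\in X$, let $U$ be the set of $\xi\in\ft X$ with $\xi(g)\in e([0,\frac12))$. Put $T=(\ft X\setminus U)\cup\chi_iU$. If $\bar\gamma\ne0$, then
$$\varphi_T(\gamma)=(\chi_i(\gamma)-1)\int_U\xi(\bar\gamma)\,d\xi .$$
The integral vanishes unless $\bar\gamma\in\ZZ g$, and it is nonzero for $\bar\gamma=g$. So a graph passes $T$ exactly when $y_i$ is invariant under $g$.

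We use these tests to make $y_i$ independent of $k_{i'}$ for $i'\neq i$. We also make $y_i$ invariant under $L_i$ for ordinary $i$, and under $n\epsilon_1$ for the seeds. From now on $y_i=y_i(x,k_i)$. Call the letter $\sigma$ {\em active at $x$} if $y_i(x,\cdot)$ depends on the $\ZZ_{q_{i\sigma}}$-coordinate of $k_i$.

\step{Exclusion tests.} Index a forbidden list $(i_j,\sigma_j)$ cyclically, and let $g_j\in X$ generate $\ZZ_{q_{i_j\sigma_j}}$. Put $\varepsilon_j(\xi)=1$ if $\xi(g_j)=1$, and $\varepsilon_j(\xi)=0$ otherwise. Let
$$T=\Big\{\xi\prod_j\chi_{i_{j-1}}^{\varepsilon_j(\xi)}:\ \xi\in\ft X\Big\}.$$
Different values of $(\varepsilon_j)$ give different cosets of $B^\perp$, so $T$ has the right measure. We have $\varphi_T(\gamma)=0$ unless $\bar\gamma=\sum t_jg_j$, and in that case
$$\varphi_T(\gamma)=\prod_j\Big(\one_{\{t_jg_j=0\}}+\frac{\chi_{i_{j-1}}(\gamma)-1}{q_{i_j\sigma_j}}\Big).$$

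Let $\gamma$ be such a difference of distinct points of the graph. If some $t_jg_j$ is zero, there is a $j$ with $t_{j-1}g_{j-1}=0\ne t_jg_j$. Then $\chi_{i_{j-1}}(\gamma)=1$, and the $j$-th factor vanishes. If none is zero, the product is nonzero exactly when all the $y_{i_j}$ differ at the two points. Hence the graph passes $T$ exactly when there is no $x$ at which all the letters of the list are active.

\step{Activation tests.} For an ordinary channel let $n_i=1$, let $h_i\in L_i$ be a primitive vector, and let $\tau_i:\ZZ^d\to\ZZ$ be linear with $\tau_i(h_i)=1$. For seed $s$ let $n_s=n$ and $\tau_s(x)=x_1$. Let $h_s$ be a multiple of $a_{1-s}\epsilon_1$ with $\tau_s(h_s)\equiv1\pmod{a_sb_sq_s^2n}$.

Fix the channel and drop its index, except from $n_i$. Put $P=abqn_i$. The group $W=\ZZ_{ab}\times H$ is the direct sum of
$$W_a=\{(t,(t\bmod a,0))\}\quad\text{and}\quad W_b=\{(t,(0,t\bmod b))\}.$$
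The character $\chi$ is nontrivial on both. So we can choose $\Theta\subset\ft W=\ft{W_a}\times\ft{W_b}$ which is the graph of a bijection $\ft{W_a}\to\ft{W_b}$ and contains $1$ and $\chi$. Then $\#\Theta=ab$, and $\sum_{\theta\in\Theta}\theta$ vanishes on $(W_a\cup W_b)\setminus\{0\}$.

Let $S\subset G$ be generated by $h$, $B$ and $\ZZ_{q^2}$, and write $x=th$ on $S$. Let $T$ consist of the characters whose restriction to $S$ has the form
$$e(\beta t)\,\theta(t,y)\,\eta(z-t,\,w\bmod n_i),$$
where $0\le\beta<1/P$, $\theta\in\Theta$, and $\eta$ is a character of $\ZZ_{q^2}\times\ZZ_{n_i}$.

Different triples give different characters of $S$. Indeed, the torsion part determines $\eta$ and $\theta|_H$, and the value at $h$ then determines $\beta$ and $\theta$. The torsion part of $S$ has order $q\#B$, so $T$ has measure $abq^2n_i/(Pq\#B)=1/\#B$. Off $S$ we have $\varphi_T=0$, and on $S$
\begin{equation}\label{eq:act}
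\varphi_T=\Big(P\int_0^{1/P}e(\beta t)\,d\beta\Big)\Big(\frac1{ab}\sum_{\theta\in\Theta}\theta(t,y)\Big)\one_{\{z\equiv t\ (q^2),\ w\equiv0\ (n_i)\}}.
\end{equation}
The first factor vanishes exactly for $t\in P\ZZ\setminus\{0\}$.

Take $M$ larger than all the $P_i|h_i|$ and all the shifts in the invariance tests. The necessity of the invariance and exclusion conditions used only differences within this range.

\step{Proof of (i).} Fix a channel $i$, a point $x$, and the $k_{i'}$ with $i'\ne i$. Consider the $Pq$ points of the graph over $(x+th,k)$, with $0\le t<P$ and $k_i\in\ZZ_q$. Sort them into $q^2n_i$ classes by the value of $(z-t,w\bmod n_i)$.

By \eqref{eq:act}, the vectors $(\theta(t,y))_{\theta\in\Theta}$ within a class are orthogonal. So a class has at most $ab$ points, and by counting it has exactly $ab$. Its vectors are the rows of a multiple of a unitary matrix. The columns $1$ and $\chi$ are then orthogonal, so $\chi(y)$ sums to zero over the class. Since $y$ has period $n_ih$, we obtain
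\begin{equation}\label{eq:van}
\sum_{t=0}^{n_i-1}\ \sum_{k_i\in\ZZ_q}\chi\big(y(x+th,k_i)\big)=0 .
\end{equation}
For an ordinary channel this shows that $y(x,\cdot)$ is not constant. So some letter is active at every $x$.

If a seed were nowhere active, \eqref{eq:van} would give a vanishing sum of $n$ roots of unity of order dividing $ab$. Write it as $\sum_{j\in\ZZ_b}c_je(j/b)$, where each $c_j$ is a sum of $a$-th roots of unity. The $b$-th cyclotomic polynomial is irreducible over $\QQ(e(1/a))$, so the $c_j$ are all equal. One of them is an empty sum, as $b>n$, so all vanish. The number of terms in each is then divisible by $a$. Thus $a\mid n$, contrary to the choice of $n$.

In each ordinary channel read off the first active letter, and let $v(x)=v(x,0)$. The resulting functions have the required invariances. By the exclusion tests they obey $\mathcal R$, and $\mu_0=\mu_1+\dots+\mu_d$.

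Here $\mu_j$ is a function of $x_j$, and $\mu_0$ is a function of $x_1+\dots+x_d$. Taking a difference in the direction $\epsilon_j$, and using $d\ge2$, we see that all their increments equal one constant $\alpha$. So $\mu_j=\alpha x_j+c_j$. At a point where seed $s$ is active we have $\mu_1=s$. Thus $\mu_1$ takes both values $0$ and $1$, and $\alpha$ is a unit.

\step{Proof of (ii).} Take $\mu_j=x_j$ and $\mu_0=\sum x_j$. In channel $i$, call a pair $(\rho,\phi)$ on a finite set {\em good} if $\rho$ is a permutation with cycles of length $a_i$ or $b_i$, and $\phi$ is an $H_i$-valued function which increases by $(1,0)$ at each step of an $a_i$-cycle and by $(0,1)$ at each step of a $b_i$-cycle. As $q_{i\sigma}>a_ib_i$, there is a good pair $(\rho_\sigma,\phi_\sigma)$ on $\ZZ_{q_{i\sigma}}$. Extend it to $\ZZ_{q_i}$ by using only that coordinate.

Choose $J_s\subset s+m\ZZ_n$ with $\#J_s=a_{1-s}$. Identify $J_s$ with $\ZZ_{a_{1-s}}$, and the rest of $\ZZ_n$ with a union of copies of $\ZZ_{a_0}\times\ZZ_{a_1}$. Let $\pi_s$ add $1$ to the $\ZZ_{a_s}$-coordinate wherever there is one. The permutations $\pi_0,\pi_1$ commute, $\pi_s$ fixes exactly $J_s$, and its other cycles have length $a_s$.

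For each channel and each $x$ we define a good pair $(\rho,\phi)$ on $\ZZ_{n_i}\times\ZZ_{q_i}$.
\begin{itemize}
\item For an ordinary channel it is $(\rho_\sigma,\phi_\sigma)$, where $\sigma$ is the letter prescribed at $x$.
\item For seed $s$, with its one letter $\sigma$, put $\rho(j,k)=(j,\rho_\sigma k)$ and $\phi(j,k)=\phi_\sigma(k)$ if $j\in J_s$. If $j\notin J_s$, put $\rho(j,k)=(\pi_sj,k)$, and let $\phi$ depend only on $j$ and increase by $(1,0)$ along $\pi_s$.
\end{itemize}
Let $\tau=\tau_i(x)$, and let $k^*$ be the second coordinate of $\rho^{-\tau}(\tau,k_i)$. Write $[\,\cdot\,]$ for the least nonnegative residue modulo $q_i$. Define the graph by $v(x,k)=v(x)$ and
$$y_i=\phi(\tau,k_i),\qquad z_i=\tau+[k_i-\tau]+q_ik^*,\qquad w=\pi_0^{-x_1}\pi_1^{-x_1}(x_1\bmod n).$$
It is periodic if $u$ and $v$ are.

The invariance tests are passed. In an ordinary channel only the prescribed letter is active. Seed $s$ is active only where $x_1\bmod n\in J_s$, and there $\mu_1=s$. So the exclusion tests are passed.

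For the activation test of a channel, take two distinct points whose difference lies in $S$, has $x$-component $th$, and makes the last factor in \eqref{eq:act} equal to $1$. They use the same pair $(\rho,\phi)$, and $\tau-\tau'\equiv t\pmod{abq^2n_i}$. So $z-\tau=z'-\tau'$. This means that $k_i-\tau\equiv k_i'-\tau'\pmod q$ and that the two values of $k^*$ agree.

For seed $s$, the first coordinate of $\rho^{-\tau}(\tau,k_i)$ is $\pi_{1-s}^{x_1}w$. This also agrees at the two points, because $h_s$ is a multiple of $a_{1-s}\epsilon_1$. Hence in all cases $(\tau,k_i)=\rho^t(\tau',k_i')$, and so $(t,y-y')\in W_a\cup W_b$.

If $ab\nmid t$, the second factor in \eqref{eq:act} vanishes. If $ab\mid t$, then $(\tau,k_i)=(\tau',k_i')$ in $\ZZ_{n_i}\times\ZZ_q$. So $n_i$ and $q$ divide $t$, and $P\mid t$. Also $t\neq0$, since the points are distinct. Hence the first factor vanishes. \Qed

\section{Tilings are spectra}

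A {\em local rule} assigns a function on $\ZZ^d$ to a set $\Lambda\subset\RR^{d+1}$. It must commute with translations by $\ZZ^d$, and its value at $x$ must depend only on the part of $\Lambda$ within a fixed distance of $(x,0)$. We regard a subset of $\ZZ^d\times G_0$ as a function on $\ZZ^d$ whose values are subsets of $G_0$.

\begin{theorem}\label{th:euclid}
Given a line system on $\ZZ^d$ and an integer $\kappa$, one can compute a polyhedral set $\Omega\subset\RR^{d+1}$ and integers $N$ and $p\ge\kappa$ with the following properties.

(i) A local rule assigns to every spectrum of $\Omega$ a solution $(\mu,u)$ and a function $v:\ZZ^d\to\ZZ_p$.

(ii) Every normalized solution, with any $v$, comes from a spectrum contained in $\frac1N\ZZ^{d+1}$. This spectrum is periodic if $u$ and $v$ are.

(iii) If $\Omega$ has a periodic spectrum, then the system has a periodic solution.
\end{theorem}

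\Proof We first stack the tests over a new cyclic factor, as in \cite{KM,GT2}. Let $E\subset G$ be the finite set of points with $|x|\le M$ at which some $\varphi_{T_j}$ is nonzero. It contains $B$. Choose a multiple $N_0$ of $\#V$ so large that
$$\sum_jN_0^j\varphi_{T_j}(\gamma)\ne0\qquad(\gamma\in E).$$
The number $R=\sum_{j=0}^rN_0^j$ is prime to $\#V$, so $V\times\ZZ_R\cong\ZZ_Q$ with $Q=R\,\#V$. Let $\pi:\ZZ^{d+1}\to G\times\ZZ_R$ be the resulting quotient map.

Assign to each $\nu\in\ft{\ZZ_R}$ an index $j(\nu)$, using $j$ exactly $N_0^j$ times. Regard $T^*=\bigcup_\nu T_{j(\nu)}\times\{\nu\}$ as a subset of $[0,1)^d\times\{0,\dots,Q-1\}$, and put
$$\Omega_1=\{(\xi,(j+\beta)/Q):\ (\xi,j)\in T^*,\ 0\le\beta<1\}\subset[0,1)^{d+1}.$$
Then $|\Omega_1|=1/\#B$. For $(x,z)\in\ZZ^{d+1}$ with $\pi(x,z)=(\gamma,t)$,
\begin{equation}\label{eq:ft}
\ft{\one_{\Omega_1}}(-x,-z)=\frac1{R\,\#B}\sum_\nu\varphi_{T_{j(\nu)}}(\gamma)\,\nu(t)\ \int_0^1e(z\beta/Q)\,d\beta .
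\end{equation}
Hence $\ft{\one_{\Omega_1}}$ has no zero in the finite set
$$E'=\{(x,z):\ |z|<Q,\ \pi(x,z)\in E\times\{0\}\}.$$
Choose $N\geq2$ so that it has no zero in $O=E'+(-\frac1N,\frac1N)^{d+1}$.

Let $\Omega$ be the polyhedral set equal a.e.\ to $\Omega_1+\{0,\dots,N-1\}^{d+1}$. Its Fourier transform is $\ft{\one_{\Omega_1}}$ times a factor which vanishes exactly when some coordinate lies in $\frac1N\ZZ\setminus\ZZ$. So $\ft{\one_\Omega}$ has no zero in $O$. Put
$$B'=\{(0,jQ/\#B):0\le j<\#B\},\qquad D_0=B'+(0,\tfrac1N)^{d+1}.$$
Then $\pi$ maps $B'$ bijectively onto $B\times\{0\}$. Also $D_0-D_0\subset O$ and $|\Omega||D_0|=1$.

Every choice above is effective. Indeed, each $\varphi_{T_j}(\gamma)$ is an explicit cyclotomic number, possibly divided by the number $\pi$, so it can be tested for vanishing and approximated.

(i) Call $\Lambda\subset\RR^{d+1}$ {\em admissible} if $D_0+\Lambda$ is a tiling and no difference of distinct points of $\Lambda$ lies in $O$. By (K2), every spectrum is admissible. For admissible $\Lambda$ put
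$$\Lambda^\sharp=\ZZ^{d+1}\cap\big(\Lambda+[0,\tfrac1N)^{d+1}\big).$$
With half-open cubes the tiling holds at every point, so $B'\oplus\Lambda^\sharp=\ZZ^{d+1}$. As $B'$ is a progression, $\Lambda^\sharp$ has period $(0,Q)$. Distinct points of $\Lambda^\sharp$ come from distinct points of $\Lambda$, so they do not differ by an element of $E'$.

Therefore $\{\gamma:(\gamma,0)\in\pi(\Lambda^\sharp)\}$ is a graph with no nonzero difference in $E$. It passes all the tests within range $M$, and Theorem \ref{th:tests}(i) supplies the local rule.

(ii) Let $\Lambda_0$ be the graph given by Theorem \ref{th:tests}(ii), and put
$$\Lambda=\pi^{-1}(\Lambda_0\times\ZZ_R)+\tfrac1N\{0,\dots,N-1\}^{d+1}.$$
A difference of points of $\Lambda$ that is not in $\ZZ^{d+1}$ has a coordinate in $\frac1N\ZZ\setminus\ZZ$. At a nonzero integer difference, \eqref{eq:ft} vanishes. This follows from the tests if $\gamma\ne0$, from the sum over $\nu$ if $\gamma=0\ne t$, and from the integral if $\gamma$ and $t$ are both $0$.

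So the exponentials of $\Lambda$ are orthogonal. Since $D_0+\Lambda$ is a tiling, $\Lambda$ is a spectrum by (K2). The construction in (i) recovers $\Lambda_0$ from it.

(iii) It suffices to turn a periodic admissible $\Lambda$ into one with a rational period lattice, for then $\Lambda^\sharp$ is periodic. We treat one coordinate at a time, using $\QQ$-linear maps as in \cite{GT4}.

Let $U$ be the finite-dimensional $\QQ$-span of $1$ and the $j$-th coordinates of $\Lambda$. For a $\QQ$-linear map $\theta:U\to\RR$ with $\theta(1)=1$, let $\Lambda_\theta$ be obtained by applying $\theta$ to the $j$-th coordinate. These maps form a real affine space, in which the rational-valued ones are dense.

Let $\theta$ be close to the inclusion. Long differences of $\Lambda$ stay long. Each of the finitely many short ones keeps its position relative to the grid $\frac1N\ZZ$ in every coordinate. So the differences still avoid $O$, and $D_0+\Lambda_\theta$ is a packing. The covolume of the perturbed period lattice is thus at least the original one. Near the inclusion this covolume is an affine function of $\theta$. Having a local minimum, it is constant. Hence $D_0+\Lambda_\theta$ is a tiling, and we may take $\theta$ rational-valued. \Qed

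\begin{theorem}\label{th:B}
Let $\ell\ge1$ be an integer, and let $\mathcal T$ be one of the following families:

(a) the sets $A\subset\ZZ^d\times G_0$ with $f*\one_A=\ell$, where $G_0$ is a finite abelian group and $f\neq0$ is finitely supported with values in $\ZZ_{\ge0}$;

(b) the sets $A\subset\ZZ^d$ for which $D+A$ is a tiling at level $\ell$, where $D\subset\RR^d$ is a bounded measurable set of positive measure.

There are a polyhedral set $\Omega\subset\RR^{d+1}$ and a local rule $\Pi$ such that
$$A\in\mathcal T\iff A=\Pi(\Lambda)\ \text{ for some spectrum $\Lambda$ of $\Omega$.}$$
This spectrum can be taken inside a fixed lattice. Moreover, $\Omega$ has a periodic spectrum if and only if $\mathcal T$ has a periodic member.
\end{theorem}

\Proof We first reduce (b) to (a). Let $F_1,\dots,F_r$ be the sets that occur as $(D-y)\cap\ZZ^d$ for a set of $y\in[0,1)^d$ of positive measure. Then $A\in\mathcal T$ if and only if $\one_{F_j}*\one_A=\ell$ for all $j$. For an integer $\beta>\ell+\max\#F_j$, this is equivalent to the single equation
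\begin{equation}\label{eq:one}
\Big(\sum_j\beta^j\one_{F_j}\Big)*\one_A=\ell\sum_j\beta^j .
\end{equation}

In case (a), apply Theorem \ref{th:euclid} with $\kappa=2^{\#G_0}$ to the line system of Theorem \ref{th:line}. Fix a map from $\ZZ_p$ onto the subsets of $G_0$. A spectrum $\Lambda$ yields $\mu,u,v$. Let $S_x$ be the subset coded by $v(x)$ if that subset lies in $\mathcal A(\mu(x),u(x))$, and the first member of this family otherwise. Put
$$\Pi(\Lambda)=\{(x,g):\alpha g\in S_x\}.$$
This is a local rule, as $\alpha$ is read from $\mu(x+\epsilon_1)-\mu(x)$.

By Theorem \ref{th:line}(i), $\Pi(\Lambda)\in\mathcal T$. By parts (ii) of Theorems \ref{th:line} and \ref{th:euclid}, every $A\in\mathcal T$ is obtained, and from a periodic spectrum if $A$ is periodic. Conversely, a periodic spectrum gives a periodic solution of the line system. Taking $S_x$ to be the first member of $\mathcal A(\mu(x),u(x))$ then gives a periodic $A\in\mathcal T$. \Qed

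\section{Periodic spectra. Undecidability}

We use three theorems of Greenfeld and Tao.
\begin{itemize}
\item[(G1)] \cite[Theorem 1.9]{GT4} Let $f:\ZZ^2\to\ZZ$ be finitely supported and $\ell\in\ZZ$. If $f*\one_A=\ell$ has a solution $A$, then it has a periodic one.
\item[(G2)] \cite{GT2} For some finite abelian group $G_0$ there is a finite set $F$ that tiles $\ZZ^2\times G_0$ but has no periodic tiling.
\item[(G3)] \cite[\S2 and Theorem 3.2]{GT3} The following problem is undecidable. The input is a finite set $\Sigma$, integers $n,q\geq1$, and sets $\mathcal S\subset\Sigma^n$ and $\mathcal C\subset\ZZ_q\times\Sigma$. The question is whether there are functions $U_j:\ZZ\to\Sigma$ and permutations $\sigma_j$ of $\ZZ_q$, $0\le j<n$, such that $(U_j(x_2+jx_1))_j\in\mathcal S$ for all $x\in\ZZ^2$ and $(\sigma_j(t\bmod q),U_j(t))\in\mathcal C$ for all $j,t$.
\end{itemize}

\begin{corollary}\label{cor:per}
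(i) If a planar set of finite positive measure has a spectrum contained in a lattice, then it has a periodic spectrum.

(ii) For every $d\ge3$ there is a polyhedral set in $\RR^d$ which has a spectrum contained in a lattice, but has no periodic spectrum, in that lattice or elsewhere.
\end{corollary}

\Proof (i) After a linear change of variables the lattice is $\ZZ^2$. By Theorem \ref{th:A} and \eqref{eq:one}, the spectra in $\ZZ^2$ are the solutions of an equation covered by (G1).

(ii) Regard the tile of (G2) as a subset of $\ZZ^{d-1}\times G_0$. It tiles this group. A periodic tiling would restrict to a periodic tiling of $\ZZ^2\times G_0$, so there is none. Now apply Theorem \ref{th:B}(a). \Qed

\begin{corollary}\label{cor:und}
No algorithm decides whether a given polyhedral set in $\RR^3$ is spectral.
\end{corollary}

\Proof Given the input of (G3), form a line system on $\ZZ^2$ with $m=2q$. For each $j$ take a channel with alphabet $\Sigma$ and subgroup $\ZZ(1,-j)$. Take one more channel, with subgroup $\ZZ^2$, whose letters are the $n$-tuples $(\sigma_j)$ of permutations of $\ZZ_q$. The rule is that $(u_j)_j\in\mathcal S$ and that $(\sigma_j(\mu_2+j\mu_1\bmod q),u_j)\in\mathcal C$ for all $j$.

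A positive instance gives a normalized solution. Conversely, any solution gives a positive instance, with the permutations $t\mapsto\sigma_j(\alpha t+c_2+jc_1)$. So the set $\Omega$ computed in Theorem \ref{th:euclid} is spectral exactly when the instance is positive. \Qed

\section{Bibliography}
\renewcommand{\refname}{\vspace{-1.2cm}}
\end{document}
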